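\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Bounding a higher multiplicative energy by sums and triple products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite set of real numbers $A$ has at least $|A|^{498/371-o(1)}$ distinct sums or at least that many distinct products. The exponent is $1.3423\ldots$, and the previous best was $135/101=1.3366\ldots$. The proof rests on an upper bound for a higher multiplicative energy, and on the fact that most triple products lie in a small set when Solymosi's inequality is nearly tight.
\end{abstract}

\maketitle

\section{Introduction}
For a finite set $A$ of real numbers, write
\[A+A=\{a+b : a,b\in A\},\qquad AA=\{ab : a,b\in A\}.\]
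The sets $A/A$ and $AAA$ are defined analogously. Throughout, logarithms are to base $2$, the notation $X\ll Y$ means $X\le CY$, and $X\lesssim Y$ means $X\le C(\log|A|)^CY$, where $C$ is an absolute constant.

The sum-product problem of Erd\H os and Szemer\'edi \cite{ESz} asks how small $\max\{|A+A|,|AA|\}$ can be. They conjectured the lower bound $|A|^{2-o(1)}$ for integers. For real numbers this was recently disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}. In the other direction, Elekes \cite{El} obtained the exponent $5/4$, and Solymosi \cite{So} proved that every set $A$ of at least two positive reals satisfies
\begin{equation}\label{sol}
|AA||A+A|^2\ge \frac{|A|^4}{4\lceil\log|A|\rceil},
\end{equation}
which gives the exponent $4/3$. Konyagin and Shkredov \cite{KS1,KS2} were the first to show that
\[\max\{|A+A|,|AA|\}\ge |A|^{4/3+c-o(1)}\]
with some $c>0$. Refinements of their method gave $c=5/5277$ \cite{Sha}, $c=2/1167$ \cite{RS}, $c=2/951$ \cite{Bl} and $c=10/4407$ \cite{Cu}. The best value we know of is $c=1/303$, due to Zhang, Wang and Zeng \cite{ZWZ}. Here we prove that $c=10/1113$ is admissible, which is about $2.7$ times as large.

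\section{Results}
We prove the following inequality.

\begin{theorem}\label{main}
Every finite set $A$ of at least two positive real numbers satisfies
\[|AA|^{154}|A+A|^{217}\gtrsim |A|^{498}.\]
\end{theorem}

An equivalent form is
\[|AA||A+A|^2\gtrsim |A|^4\left(\frac{|A|^{128}}{|AA|^{91}}\right)^{1/217},\]
so the theorem gains a power of $|A|$ over \eqref{sol} whenever $|AA|\le|A|^{128/91-\varepsilon}$. Some restriction on $|AA|$ is necessary for such a gain, as $A=\{1,\ldots,n\}$ shows. Applying the theorem to the positive elements of $A$ or of $-A$, we get a new sum-product estimate.

\begin{corollary}
Every finite set $A$ of at least two real numbers satisfies
\[\max\{|A+A|,|AA|\}\gtrsim |A|^{498/371}=|A|^{4/3+10/1113}.\]
\end{corollary}

Besides \eqref{sol}, the only substantial result we use is the Szemer\'edi--Trotter theorem \cite{SzT}: between $u$ points and $v$ lines in the real plane there are $O((uv)^{2/3}+u+v)$ incidences.

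\subsection{Proof of Theorem \ref{main}}
We begin with an informal sketch, on which nothing below depends. Let $n=|A|$. Pretend that $|A+A|$ and $|AA|$ are both about $n^{4/3}$, and that $A\times A$ lies on $n^{4/3}$ rays from the origin, with $\tau=n^{2/3}$ points on each. Then Solymosi's count has no slack, so sums of points from a short bunch of consecutive rays must often coincide. This gives the abscissae along a ray additive structure, and therefore their ratios are nearly all distinct. So far this is the strategy of Konyagin and Shkredov \cite{KS1,KS2}, in the form given to it by Rudnev and Stevens \cite{RS}.

We draw two different conclusions from it. First, most triple products of elements of $A$ lie in a set which is hardly larger than $AA$. Second, the coinciding sums produce about $\tau^2=n^{4/3}$ solutions $x,x'\in A/A$ of one equation $\alpha x+1=\beta x'$. By the first conclusion and the Szemer\'edi--Trotter theorem, such an equation has at most about $|AA|^{2/3}=n^{8/9}$ solutions. The gap between $n^{4/3}$ and $n^{8/9}$ is the source of our gain.

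\medskip

We turn to the proof. We may assume that $n=|A|$ is large. Put
\[|A+A|=Kn,\qquad |AA|=Mn,\qquad r(c)=|\{(a,b)\in A^2 : b=ca\}|.\]
We use the multiplicative energy and one higher moment,
\[E(A)=\sum_c r(c)^2,\qquad \Phi(A)=\sum_c r(c)^{52/23}.\]
Define $T$ by $\Phi(A)=n^2T^{29/23}$. Since $\sum_c r(c)=n^2$, the inequalities of Cauchy--Schwarz and H\"older give
\begin{equation}\label{T}
\frac{n^3}{M}\le E(A)\le n^2T,\qquad\text{and hence}\qquad T\ge \frac nM.
\end{equation}
The theorem follows from two lemmas. In both, $A$ is a set of positive reals, $n$ is sufficiently large, and
\begin{equation}\label{range}
KM^{4/3}\le n^{9/10}.
\end{equation}

\begin{lemma}\label{triple}
There is a set $W\subset AAA$ with
\[|W|^{40}\lesssim K^{204}M^{251}T^{58}n^{-137}\]
which contains the product of all but at most $n^3/(\log n)^3$ triples in $A^3$.
\end{lemma}

\begin{lemma}\label{energy}
Let $V$ and $W$ be nonempty finite sets of positive reals. Suppose that $A'\subset A$ satisfies $\Phi(A')\ge\Phi(A)/2$, and that $|aV\cap W|\ge 3|V|/4$ for every $a\in A'$. Then
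\[\Phi(A)^{23}\lesssim |A+A|^{46}\,\frac{|W|^8}{|V|^6}.\]
\end{lemma}

We must show that $K^{217}M^{154}\gtrsim n^{127}$. First we regularize $A$, much as in \cite{RS,Cu}. Let $n_0$ be its initial size. As long as $A$ has a subset $A'$ with $|A'|\ge(1-1/\log n_0)|A|$ and $\Phi(A')<\Phi(A)/2$, replace $A$ by $A'$. Since $1\le\Phi\le n_0^4$, there are at most $4\log n_0$ replacements, and at least $n_0/256$ elements survive. It is enough to prove the theorem for the resulting set, to which $A,n,K,M,T$ now refer. It has the property that
\begin{equation}\label{regular}
\Phi(A')\ge\Phi(A)/2\quad\text{whenever } A'\subset A \text{ and } |A\setminus A'|\le n/\log n_0.
\end{equation}

We may assume that $K^{217}M^{154}\le n^{127}$. By \eqref{sol} we have $K^2M\gtrsim n$, so
\[(KM^{4/3})^{273}=\frac{(K^{217}M^{154})^5}{(K^2M)^{406}}\lesssim n^{229}.\]
As $229/273<9/10$, condition \eqref{range} holds.

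By dyadic pigeonholing, there are $V\subset AA$ and $\Delta\ge1$ such that every element of $V$ has at least $\Delta$ representations as a product of two elements of $A$, and $\Delta|V|\gg n^2/\log n$. Since $\Delta^2|V|\le E(A)\le n^2T$, we have
\[|V|\gtrsim n^2/T.\]
Take $W$ from Lemma \ref{triple}, and let $A'=\{a\in A: |aV\cap W|\ge3|V|/4\}$. Each $a\in A\setminus A'$ is the first entry of at least $\Delta|V|/4\gg n^2/\log n$ triples whose product is outside $W$. Hence $|A\setminus A'|\ll n/(\log n)^2$, and by \eqref{regular} Lemma \ref{energy} applies. It gives
\[n^{46}T^{29}\lesssim K^{46}n^{46}\,|W|^8\,T^6n^{-12}.\]
Taking fifth powers and inserting the bound on $|W|$, we get
\[T^{115}n^{60}\lesssim K^{230}|W|^{40}\lesssim K^{434}M^{251}T^{58}n^{-137}.\]
Thus $T^{57}n^{197}\lesssim K^{434}M^{251}$. Finally $T\ge n/M$ yields $n^{254}\lesssim K^{434}M^{308}$, which is the square of the required inequality.
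\qed

\subsection{Bunches of rays}
Both lemmas depend on a geometric statement, Lemma \ref{bunch} below. We first record a form of the ``few sums, many products'' principle of Elekes and Ruzsa \cite{ER}. For a finitely supported function $f:\mathbb R\setminus\{0\}\to[0,\infty)$, define $\|f\|_\times$ by
\[\|f\|_\times^4=\sum_{c\ne0}\Big(\sum_{x\neq0} f(x)f(cx)\Big)^2=\int|\widehat f|^4.\]
The Fourier transform is taken on the discrete multiplicative group $\mathbb R\setminus\{0\}$, and the dual group has total measure one. The first expression shows that $\|f\|_\times$ is monotone in $f$, and the second shows that it obeys the triangle inequality. The next lemma and its proof are known, see \cite{MRS} and \cite[Section 2]{RS}.

\begin{lemma}\label{fsmp}
Let $Y$ and $Z$ be sets of $\tau$ real numbers each. For $x\neq0$ let $f(x)=|\{(y,z)\in Y\times Z: y+z=x\}|$. Then $\|f\|_\times^4\ll\tau^6\log(2\tau)$.
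\end{lemma}

\begin{proof}
Write $f=\sum_{z\in Z}f_z$, where $f_z$ is the indicator of $(Y+z)\setminus\{0\}$. Then $|\widehat f|^2\le\tau\sum_z|\widehat{f_z}|^2$. So $\|f\|_\times^4$ is at most $\tau^2$ times the number of solutions of
\[\frac{y_1+z}{y_2+z}=\frac{y_3+z'}{y_4+z'},\qquad y_i\in Y,\quad z,z'\in Z.\]
For each solution, $(-z,-z')$, $(y_1,y_3)$ and $(y_2,y_4)$ are collinear points of $X\times X$, where $X=Y\cup(-Z)$. There are $O(\tau^4)$ triples with a repeated point. By the Szemer\'edi--Trotter theorem, for $2\le k\le|X|$ there are $O(\tau^4/k^3)$ lines with at least $k$ points of $X\times X$. Summing over dyadic $k$ gives $O(\tau^4\log(2\tau))$ collinear triples in total.
\end{proof}

A \emph{ray} is an open half-line from the origin into the positive quadrant. An unordered pair of points of this quadrant is \emph{split} if its points lie on different rays. Two different rays have linearly independent directions, which gives the following fact.
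\begin{quote}
$(*)$ If two distinct split pairs have the same sum, then each of them has a point on a ray which the other pair misses.
\end{quote}
For $P\subset A\times A$ and $c>0$, put
\[R_P(c)=|\{p\in P: cp\in P\}|,\qquad \|R_P\|_2^2=\sum_cR_P(c)^2.\]
If no ray meets both $P$ and $P'$, then $R_{P\cup P'}=R_P+R_{P'}$.

The closest relative of the next lemma is \cite[Proposition 1]{RS}, which treats one ray at a time. We lose less by treating all rays of a bunch together.

\begin{lemma}\label{bunch}
Let $P\subset A\times A$ consist of exactly $\tau$ points on each of $s$ rays, where $s\tau\ge2^7|A+A|$. Put
\[N=\frac{|A+A|^2}{s\tau^2},\qquad L=\lceil2^{13}N\rceil.\]
Then $2^{12}\le L\le s$ and $L\ll N$. Moreover, there is a family of between $s/(4L)$ and $s/L$ sets $B\subset P$, no two meeting the same ray, such that each $B$ lies on at most $L$ rays and satisfies
\[|B|\ge \frac{L\tau}{16},\qquad |B+B|\le2^{-11}L^2\tau^2,\qquad \|R_B\|_2\lesssim L^4\tau.\]
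\end{lemma}

\begin{proof}
Since $\tau\le n\le|A+A|$, we have $s\ge2^7$. As in \cite{So}, the sums of points on two consecutive rays are distinct and lie strictly between these rays, so $(s-1)\tau^2\le|A+A|^2$. Hence $N\ge1/2$ and $2^{12}\le L\le2^{14}N\le s$.

Order the rays by slope, and form $\lfloor s/L\rfloor\ge s/(2L)$ disjoint blocks of $L$ consecutive rays. The points of $P$ on one block form a \emph{bunch}. The sumsets of different bunches lie in disjoint sectors, and all are contained in $(A+A)\times(A+A)$. So at least half of the bunches $C$ satisfy
\[|C+C|\le \frac{4L|A+A|^2}{s}=4LN\tau^2\le2^{-11}L^2\tau^2.\]
It remains to find a suitable $B$ inside each such $C$.

There are at least $L^2\tau^2/4$ split pairs in $C$, so at least $L^2\tau^2/8$ of them share their sum with another one. For each shared sum, arrange the split pairs with that sum in a cycle, and let $e^*$ be the successor of $e$. The map $e\mapsto e^*$ is injective, preserves sums and has no fixed point.

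For a ray $\ell$ of the block and $p\in C\setminus\ell$, let $g_\ell(p)$ be the number of $p'\in C\cap\ell$ such that $\{p,p'\}^*$ is defined and misses $\ell$. By $(*)$,
\[\sum_\ell\sum_{p\in C\setminus\ell} g_\ell(p)\ge L^2\tau^2/8.\]
Fix $\ell$ for which the inner sum is at least $L\tau^2/8$, and set
\[B=\{p\in C\setminus\ell: g_\ell(p)\ge\tau/16\}.\]
Since $g_\ell\le\tau$ and $|C|=L\tau$, we have $|B|\ge L\tau/16$.

Let $\nu$ be the slope of $\ell$, and let $\pi(a,b)=b-\nu a$. This linear map vanishes on $\ell$. On every other ray it is injective and does not vanish. For $y\ne0$ define
\begin{align*}
m(y)&=|\{p\in B:\pi(p)=y\}|,\\
h(y)&=|\{(u,u')\in(C\setminus\ell)^2:\pi(u)+\pi(u')=y\}|.
\end{align*}
If $p'$ is counted by $g_\ell(p)$ and $\{p,p'\}^*=\{u,u'\}$, then $\pi(u)+\pi(u')=\pi(p)$. Different choices of $(p,p')$ give different pairs $\{u,u'\}$. Therefore
\[\frac{\tau}{16}\,m(y)\le h(y).\]
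Splitting according to the rays of $u$ and $u'$, we see that $h$ is a sum of at most $L^2$ functions of the kind considered in Lemma \ref{fsmp}. Hence $\|h\|_\times\lesssim L^2\tau^{3/2}$, and so $\|m\|_\times\lesssim L^2\tau^{1/2}$. Finally, $\pi(cp)=c\pi(p)$ implies $R_B(c)\le\sum_ym(y)m(cy)$. Thus $\|R_B\|_2\le\|m\|_\times^2\lesssim L^4\tau$.
\end{proof}

\subsection{Proof of Lemma \ref{triple}}
Write $\Phi=\Phi(A)$, and put
\[\varepsilon=(\log n)^{-3},\qquad H=\frac{\varepsilon^2n^3}{2M}.\]
For $U\subset A\times A$, let $\mathcal E(U)=\sum_\ell|U\cap\ell|^2$, the sum being over all rays.

\medskip
\emph{Step 1: a decomposition of $A\times A$.}
Start with $U_1=A\times A$, and suppose that $\mathcal E(U_j)>H$. By dyadic pigeonholing there is an integer $\tau_j$ such that the number $s_j$ of rays with $\tau_j\le|U_j\cap\ell|<2\tau_j$ satisfies
\[e_j:=s_j\tau_j^2\gg\mathcal E(U_j)/\log n.\]
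In particular $e_j\gtrsim H$. By \eqref{range},
\[s_j\tau_j\ge e_j/n\gtrsim n^2/M\ge n^{1/10}|A+A|.\]
So we may apply Lemma \ref{bunch} to a set consisting of $\tau_j$ points of $U_j$ from each of these rays, with $N=|A+A|^2/e_j$. Let $P_j$ be the union of the sets $B$ which it provides. Then $|P_j|\ge s_j\tau_j/64$ and
\begin{equation}\label{RP}
\|R_{P_j}\|_2\lesssim \frac{s_j}{L}\,L^4\tau_j\ll\frac{|A+A|^6}{\tau_je_j^2}.
\end{equation}
Put $U_{j+1}=U_j\setminus P_j$. Then
\[\mathcal E(U_j)-\mathcal E(U_{j+1})\ge\tau_j|P_j|\gg\mathcal E(U_j)/\log n.\]
Since $\mathcal E(U_1)\le n^3$ and $H\ge1$, after $J\ll(\log n)^2$ steps we reach a set with $\mathcal E(U_{J+1})\le H$.

\medskip
\emph{Step 2: popular triple products.}
For a parameter $\theta>0$, let $W$ be the set of those $w\in AAA$ for which at least $\theta$ elements $a\in A$ satisfy $w/a\in AA$. Then
\begin{equation}\label{Wsize}
|W|\le n|AA|/\theta.
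\end{equation}
Suppose that more than $\varepsilon n^3$ triples in $A^3$ have their product outside $W$. We shall deduce a lower bound on $\theta$.

Let $p=(a,b)$ and $p'=(a',b')$ be points of $A\times A$ on a common ray, so that $ab'=a'b$, and let $y\in A$. Call $(p,p',y)$ \emph{bad} if $ab'y\notin W$. This condition is symmetric in $p$ and $p'$. Let $G_y$ be the set of pairs in $A^2$ whose product, multiplied by $y$, is outside $W$. Bad triples with a given $y$ correspond to ordered pairs of elements $(a,b'),(a',b)$ of $G_y$ with equal products. By the Cauchy--Schwarz inequality, the number of bad triples is therefore at least
\[\sum_{y\in A}\frac{|G_y|^2}{|AA|}\ge\frac{\varepsilon^2n^5}{|AA|}=2nH.\]
At most $nH$ of them have both points in $U_{J+1}$. For each of the others, consider the first $j$ such that $P_j$ contains one of the two points. The other point then belongs to $U_j$. By symmetry and pigeonholing, there is a $j$ for which the set $\mathcal Q$ of bad triples with $p\in P_j$ and $p'\in U_j$ has size
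\[|\mathcal Q|\gtrsim nH.\]

\medskip
\emph{Step 3: counting $\mathcal Q$.}
Map $(p,p',y)\in\mathcal Q$ to $(a',b',v)$, where $v=ay\in AA$. The number $w=b'v$ lies in $AAA\setminus W$, and $w/a'=by\in AA$. So for given $b'$ and $v$ there are fewer than $\theta$ possibilities for $a'$. The image of the map thus has at most $n|AA|\theta$ elements.

Two triples with the same image have the form $(p,p',y)$ and $(cp,p',y/c)$. For a given $c$ there are $R_{P_j}(c)$ choices for $p$, then fewer than $2\tau_j$ choices for $p'$, and at most $r(c)$ choices for $y$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
(nH)^2\lesssim n|AA|\theta\cdot\tau_j\sum_cR_{P_j}(c)r(c).
\end{equation}
Clearly $R_{P_j}(c)\le r(c)^2$. H\"older's inequality with exponents $40/17$ and $40/23$ gives
\[\sum_cR_{P_j}(c)r(c)\le\sum_cR_{P_j}(c)^{17/20}r(c)^{13/10}\le\|R_{P_j}\|_2^{17/20}\,\Phi^{23/40}.\]
Also $e_j\tau_j^{6/23}=s_j\tau_j^{52/23}\le\Phi$, so that $\tau_j^{3/20}\le(\Phi/e_j)^{23/40}$. Using \eqref{RP} and $e_j\gtrsim H$, we obtain
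\begin{align*}
\tau_j\sum_cR_{P_j}(c)r(c)&\lesssim\tau_j^{3/20}|A+A|^{51/10}e_j^{-17/10}\Phi^{23/40}\\
&\lesssim|A+A|^{51/10}\Phi^{23/20}H^{-91/40}.
\end{align*}
Together with \eqref{CS}, this shows that $\theta\gtrsim\theta_0$, where
\[\theta_0=\frac{nH^{171/40}}{|AA||A+A|^{51/10}\Phi^{23/20}}.\]

The implied constants do not depend on $\theta$. So if we choose $\theta=\theta_0(\log n)^{-C}$ with a large absolute constant $C$, then the supposition of Step 2 is false, and at most $\varepsilon n^3$ triples have their product outside $W$. For this choice \eqref{Wsize} gives
\[|W|^{40}\lesssim|AA|^{80}|A+A|^{204}\Phi^{46}H^{-171}\lesssim K^{204}M^{251}T^{58}n^{-137},\]
as claimed.
\qed

\subsection{Proof of Lemma \ref{energy}}
By dyadic pigeonholing, there is a set $P\subset A'\times A'$, consisting of exactly $\tau$ points on each of $s$ rays, such that
\begin{equation}\label{class}
s\tau^{52/23}\gtrsim\Phi(A')\ge\Phi(A)/2.
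\end{equation}
From $\tau\le n$, \eqref{T} and \eqref{range} we get
\[s\tau\gtrsim n^2(T/n)^{29/23}\ge n^2M^{-4/3}\ge n^{1/10}|A+A|.\]
So Lemma \ref{bunch} applies. Let $N$ and $L$ be as there, and fix one of the sets $B$.

\medskip
\emph{Step 1: many solutions of one equation.}
Each point of $B$ belongs to at least $|B|-\tau\ge L\tau/32$ split pairs in $B$, so there are at least $2^{-10}L^2\tau^2$ such pairs. As $|B+B|\le2^{-11}L^2\tau^2$, at least $2^{-11}L^2\tau^2$ of them share their sum with another split pair in $B$. Call these pairs \emph{shared}.

The \emph{type} of a split pair $\{(a,\lambda a),(a',\mu a')\}$ with $\lambda<\mu$ is the triple $(\lambda,\mu,a/a')$. Two pairs of the same type are dilates of each other. Hence the number of ordered couples of split pairs in $B$ with equal types is at most $\|R_B\|_2^2\lesssim L^8\tau^2$. By the Cauchy--Schwarz inequality, the number of different types of shared pairs is
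\[\gtrsim\frac{(L^2\tau^2)^2}{L^8\tau^2}=\frac{\tau^2}{L^4}.\]

For each of these types, choose a shared pair of that type and another split pair in $B$ with the same sum. By $(*)$, we obtain a relation
\[(a,\lambda a)+(a',\mu a')=(a'',\kappa a'')+(a''',\nu a'''),\]
where $\nu\notin\{\lambda,\mu,\kappa\}$ and $a,a',a'',a'''\in A'$. Subtract $\nu$ times the first coordinate from the second, and divide by $(\mu-\nu)a'$. This gives
\[\frac{\lambda-\nu}{\mu-\nu}\cdot\frac a{a'}+1=\frac{\kappa-\nu}{\mu-\nu}\cdot\frac{a''}{a'}.\]
There are at most $L^3$ possibilities for $(\lambda,\mu,\nu)$, and we fix the most frequent one. We find a number $\alpha\ne0$, a set $\Gamma$ of at most $L$ nonzero reals, and a set $X\subset A'/A'$ such that
\begin{equation}\label{lower}
|X|\gtrsim\tau^2/L^7\qquad\text{and}\qquad \alpha X+1\subset\Gamma\cdot(A'/A').
\end{equation}

\medskip
\emph{Step 2: few solutions of that equation.}
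If $a,a'\in A'$, then at least $|V|/2$ elements $v\in V$ satisfy both $av\in W$ and $a'v\in W$. So each element of $A'/A'$ has at least $|V|/2$ representations as a ratio of two elements of $W$. In particular $L\le s\le|A'/A'|\le|W|^2$.

It follows that for each $x\in X$ there are at least $|V|^2/4$ quadruples with
\[x=\frac{w_1}{w_2},\qquad \alpha x+1=\frac{w_3}{w_4},\qquad w_1,w_2,w_4\in W,\quad w_3\in\Gamma W.\]
For such a quadruple, the point $(w_1,w_3)\in W\times\Gamma W$ lies on the line with slope $\alpha w_4/w_2$ and intercept $w_4$. This line determines $(w_2,w_4)$, and the quadruple determines $x$, so all these incidences are distinct. There are at most $L|W|^2$ points and $|W|^2$ lines. By the Szemer\'edi--Trotter theorem and $L\le|W|^2$,
\begin{equation}\label{upper}
|X||V|^2\ll L^{2/3}|W|^{8/3}+L|W|^2\ll L^{2/3}|W|^{8/3}.
\end{equation}

Comparing \eqref{lower} with \eqref{upper} and cubing, we get
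\[\tau^6\lesssim L^{23}\,\frac{|W|^8}{|V|^6}\ll\left(\frac{|A+A|^2}{s\tau^2}\right)^{23}\frac{|W|^8}{|V|^6}.\]
Thus $s^{23}\tau^{52}\lesssim|A+A|^{46}|W|^8|V|^{-6}$, and \eqref{class} completes the proof.
\qed

\subsection{Remarks}
The earlier improvements on $4/3$ end with a lower bound for the sumset of a set with small third additive energy. That stage is absent here, and Lemmas \ref{triple} and \ref{energy} take its place. Two of their ingredients have predecessors. Step 3 in the proof of Lemma \ref{triple} is a relative of the lower bound for $|A(A\cap\lambda^{-1}A)|$ in \cite{RS}. The idea of playing the multiplicative structure of a set of ratios against that of its shift, by means of the Szemer\'edi--Trotter theorem, was used by Shkredov \cite{Shk} in the study of difference sets.

\medskip

The main inequality of \cite{ZWZ} is $|AA|^{204}|A+A|^{301}\gtrsim|A|^{675}$. Multiplying Theorem \ref{main}, raised to the power $107/91$, by \eqref{sol}, raised to the power $298/13$, gives the same inequality with $677$ in place of $675$.

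\end{document}
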